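\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\title{Finiteness of the space of genus-one helicoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\r{\mathbb{R}}
\def\q{\mathbb{Q}}
\def\c{\mathbb{C}}
\def\z{\mathbb{Z}}
\def\ri{{\rm i}}
\def\re{{\rm e}}
\def\sE{\mathsf{E}}
\def\sD{\mathsf{D}}
\def\sR{\mathsf{R}}
\def\sS{\mathsf{S}}
\def\bo{\boldsymbol{\omega}}
\def\be{\boldsymbol{\eta}}
\def\td{\mathop{\rm tr.deg}\nolimits}

\newenvironment{proof}{\trivlist
\item[\hskip\labelsep{\em Proof}\,:]}{\hfill{$\Box$}\endtrivlist}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}

\begin{document}
\maketitle

\section{Introduction and preliminaries}\label{sec:intro}
D. Hoffman, H. Karcher and F. Wei found two ways of adding handles to the helicoid \cite{hkw1}. One of their surfaces, ${\cal H}_1$, is singly periodic. L. Ferrer and F. Mart\'{\i}n \cite{fm} placed it in a family of surfaces with helicoidal ends and gave a new proof of its uniqueness among surfaces containing the same lines. Together with A. Alarc\'on they later assumed only the symmetry about the vertical line \cite{afm}. The other surface has a single handle, and it led to the main uniqueness problem of the subject.

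By a {\em genus-one helicoid} we mean a complete embedded minimal surface in $\r^3$ that is homeomorphic to a once-punctured torus. Such surfaces exist by the work of M. Weber, D. Hoffman and M. Wolf \cite{whw}, and by a different construction of Hoffman and B. White \cite{hw1}. After W.H. Meeks and H. Rosenberg proved the uniqueness of the helicoid \cite{mr}, it became natural to expect that there is only one genus-one helicoid up to similarity. The strongest general results in this direction are due to J. Bernstein and C. Breiner. They showed that every genus-one helicoid is symmetric about a normal line \cite{bb3}, and that the space of these surfaces is compact \cite{bb2}. For surfaces containing two lines, compactness had been proved in \cite{hw2}. These results leave open whether a genus-one helicoid can be deformed, so the moduli space might still have positive dimension. Our main result excludes this (see Theorem \ref{th:finite}):
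\begin{quote}\em Up to similarities of $\r^3$, there are only finitely many genus-one helicoids.
\end{quote}
We make no symmetry or nondegeneracy assumption. The heart of the proof does not use embeddedness either, and it applies to the immersed surfaces with a helicoidal end studied by A.I. Bobenko \cite{bob} (see Theorems \ref{th:data} and \ref{th:rigid}):
\begin{quote}\em Every solution of the period problem for an immersed genus-one helicoid is isolated. The corresponding surface is symmetric about a normal line.
\end{quote}
The second sentence is the genus-one case of a conjecture of Bobenko, proved for embedded surfaces in \cite{bb3}. We do not prove uniqueness, and our method gives no bound for the number of surfaces.

The period problem is a system of four real transcendental equations in four real unknowns. We make no attempt to locate its solutions, and study instead a hypothetical curve of them. Along such a curve we obtain a conservation law and, one derivative higher, an algebraic relation between the Weierstrass data and their complex conjugates. A transcendence theorem of Ax--Schanuel type forbids this relation, except for a short list of special families of tori. These families are then excluded using the vertical period condition and the conservation law.

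The conservation law comes from Riemann's bilinear relations, which are also used in \cite{fm}. It is an analogue of the Lagrangian property of the period map found by J. P\'erez and A. Ros \cite{pr}. The transcendence argument goes back to J. Ax \cite{ax}, and the form we need is due to D. Bl\'azquez-Sanz, G. Casale, J. Freitag and J. Nagloo \cite{bcfn}.

We take two facts about embedded surfaces from the literature.
\begin{enumerate}[{\sc F}.1]
\item A genus-one helicoid is properly embedded \cite{cm}, and it is similar to a surface satisfying the assumptions {\sc A.1}--{\sc A.3} of Sect. \ref{sec:data} \cite[Theorem 1.1 and Corollary 1.2]{bb1}.
\item Every sequence of genus-one helicoids has a subsequence which, after similarities are applied to its terms, converges smoothly on compact sets and with multiplicity one to a genus-one helicoid \cite{bb2}.
\end{enumerate}

Sect. \ref{sec:data} determines the Weierstrass data and states the differential identities satisfied by their periods. In Sect. \ref{sec:space} we prove rigidity and finiteness. The claims used in these two sections are proved in Sect. \ref{sec:app}.

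\section{Determination of the Weierstrass representation}\label{sec:data}
We consider conformal minimal immersions
$$X={\rm Re}\int\Big(\tfrac12(g^{-1}-g),\ \tfrac{\ri}{2}(g^{-1}+g),\ 1\Big)\Phi_3:\ M\longrightarrow\r^3$$
with the following properties:
\begin{enumerate}[{\sc A}.1]
\item $M$ is conformally a torus minus one point, the end.
\item $\Phi_3$ has a double pole at the end.
\item $\frac{dg}{g}-\ri\,\Phi_3$ is holomorphic at the end.
\end{enumerate}
Any surface similar to one of these is called an {\em immersed genus-one helicoid}. The assumptions do not depend on the orientation of $M$, and they are preserved by the rotations that map the vertical axis to itself.

\subsection{The underlying complex structure and the height differential}
Write $M=\c/\Lambda-\{0\}$, where $\Lambda=\z+\tau\z$ and ${\rm Im}\,\tau>0$. Let $\wp$ and $\zeta$ be the Weierstrass functions of $\Lambda$, and put $\eta(\omega)=\zeta(z+\omega)-\zeta(z)$ for $\omega\in\Lambda$. We use the row vectors
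$$\bo=(\omega_1,\omega_2)=(1,\tau),\qquad \be=(\eta_1,\eta_2)=(\eta(\omega_1),\eta(\omega_2)),$$
and the notation $U\wedge V=U_1V_2-U_2V_1$. Legendre's relation reads $\be\wedge\bo=2\pi\ri$.

The only pole of $\Phi_3$ has no residue. Hence, for some $a\in\c-\Lambda$ and $b\neq0$,
\begin{equation}\label{phi}
\phi:=\ri\,\Phi_3=-2b\,\big(\wp(z)-\wp(a)\big)\,dz .
\end{equation}

\subsection{The Gauss map}
The zeros and poles of $g$ are the zeros of $\Phi_3$, with the same orders. By {\sc A.3}, $g$ has as many zeros as poles. Thus $2a\notin\Lambda$, and we may assume that $g(a)=0$ and $g(-a)=\infty$. It follows that
$$\frac{dg}{g}=\big(-2b\,\wp(z)+\zeta(z-a)-\zeta(z+a)+c\big)\,dz$$
for a constant $c$. Since $g$ is single valued, $2(b-a)\eta(\omega)+c\,\omega\in2\pi\ri\,\z$ for all $\omega\in\Lambda$. By Legendre's relation this means that $\varepsilon:=2(a-b)$ belongs to $\Lambda$ and $c=\eta(\varepsilon)$. After adding a period to $a$, we have $\varepsilon\in\{0,1,\tau,1+\tau\}$.

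Fix one of these four choices. Let $\vartheta$ be the Jacobi theta function with zeros at $\varepsilon/2+\Lambda$, and let $\theta_1$ be the odd one. Then $g=\kappa\,g_0$, where $\kappa\in\c^*$ and
\begin{equation}\label{g0}
g_0(z)=\frac{\vartheta(z-b)}{\vartheta(z+b)}\,\exp\Big(2b\,\frac{\theta_1'(z)}{\theta_1(z)}\Big),\qquad g_0(z)\,g_0(-z)=1 .
\end{equation}
Theta function data of this kind appear in \cite{bob}. The parameters range over
$${\cal D}=\{(b,\tau)\;\mid\;{\rm Im}\,\tau>0,\ 2b\notin\Lambda\},\qquad\mbox{with } a=b+\varepsilon/2 .$$
On $\cal D$ we define $Z=\zeta(a)-\eta(\varepsilon)/2$ and
$$x=b^2\wp(a),\quad y=b^3\wp'(a),\quad w=b^4\wp''(a),\quad \mu=bZ+x,\quad \Delta=w+2y\mu .$$
Notice that $y$ never vanishes. If $L=\log\vartheta(b)$ and primes denote derivatives in $b$, then
$$L'=Z-\eta_1b,\qquad L''=-\wp(a)-\eta_1,\qquad \mu=bL'-b^2L'' .$$

\subsection{The period problem}
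Let $Q$ and $P$ be the vectors of periods of $\phi$ and $g_0\phi$ along the cycles $\omega_1,\omega_2$, and put $W=\bo/b$. These vectors are holomorphic on $\cal D$, and
\begin{equation}\label{Q}
Q=2b\,\big(\be+\wp(a)\,\bo\big)=-2b^2L''\,W-(0,4\pi\ri\,b),\qquad Q\wedge W=4\pi\ri .
\end{equation}
The substitution $z\mapsto-z$ shows that $g_0^{-1}\phi$ also has periods $P$. We differentiate along the vector fields
$$\sE=b\,\partial_b,\qquad \sD=4\pi\ri\,b^2\,\partial_\tau-2b^2L''\,\sE ,$$
which are independent everywhere on $\cal D$.

\begin{enumerate}[{\sc {Claim} P}.1]
\item We have $[\sE,\sD]=2\sD+2y\sE$, and
$$\begin{array}{llll}
\sE x=2x+y,& \sE y=3y+w,& \sE w=4w+12xy,& \sE\mu=\mu+y,\\[2pt]
\sD x=\frac43w+2\mu y,\ & \sD y=12xy+2\mu w,\ & \sD w=6y^2+12x\Delta,\ & \sD\mu=\Delta-y,\\[2pt]
\sE Q=Q+2yW,& \sE W=-W,& \sD Q=2\Delta W,& \sD W=-Q .
\end{array}$$
\item $P\wedge dP=Q\wedge dQ-8\pi\ri\,d\mu$.
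\item $\mu\,\sE^2P=(\mu+y)\,\sE P+(12x\mu-4\mu^2-w)\,P$.
\end{enumerate}
The first two claims give
\begin{equation}\label{wr}
P\wedge\sE P=-8\pi\ri\,\mu,\qquad P\wedge\sE^2P=-8\pi\ri\,(\mu+y).
\end{equation}

\begin{theorem}\label{th:data}
Up to similarity, the immersed genus-one helicoids are exactly the surfaces with Weierstrass data $(g_0,-\ri\phi)$ for which $(b,\tau)$ belongs to
$${\cal S}_\varepsilon=\{(b,\tau)\in{\cal D}\;\mid\;Q\in\r^2,\ P\in\ri\,\r^2\}$$
for one of the four choices of $\varepsilon$. Each of them is invariant under the $180^\circ$ rotation about a normal line.
\end{theorem}
\begin{proof}
The period conditions are ${\rm Re}\int\Phi_3=0$ and $\int g\Phi_3=\overline{\int g^{-1}\Phi_3}$ on all cycles. They say that $Q$ is real and $|\kappa|^2P=-\overline P$. If $P=0$ at some point, then (\ref{wr}) gives $y=0$ there, which is impossible. Hence $|\kappa|=1$ and $P$ is imaginary, and a rotation about the vertical axis makes $\kappa=1$. The converse is clear.

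By (\ref{phi}) and (\ref{g0}), the map $z\mapsto-z$ preserves $dX_1$ and reverses $dX_2$ and $dX_3$. So it is induced by the $180^\circ$ rotation about a line parallel to the $x_1$-axis. This line meets the surface at the half periods, where $g=\pm1$, and so it is normal to the surface.
\end{proof}
The reduction of the symmetry to the condition $P\neq0$ is taken from \cite{bb3}, where this condition is deduced from embeddedness.

We need one more identity. Where $\Delta\neq0$, put
$$\sR=\sE-\frac{y}{\Delta}\,\sD,\qquad \sS=\frac{1}{2\Delta}\,\sD .$$
By {\sc Claim P.1},
$$\sR Q=Q,\qquad \sS Q=W,\qquad A:=\sR\mu=\mu+\frac{y^2}{\Delta},\qquad B:=\sS\mu=\frac{\Delta-y}{2\Delta}.$$
Let $\cal R$ be the ring $\c[x,y,w,\mu,(\mu\Delta)^{-1}]$, with $x,y,w,\mu$ regarded as indeterminates.

\begin{enumerate}[{\sc {Claim} P}.1]
\setcounter{enumi}{3}
\item There is a cubic form $C(\lambda,\nu)=C_0\lambda^3+\dots+C_3\nu^3$ with coefficients in $\cal R$ such that
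$$\dot P\wedge\ddot P-\dot Q\wedge\ddot Q=C(\lambda,\nu)$$
along any arc in $\{\mu\Delta\neq0\}$ with velocity $\lambda\sR+\nu\sS$. The rational function $C_0/A^3$ does not belong to $\c(\mu)$.
\end{enumerate}

\section{The space of complete examples}\label{sec:space}
\begin{theorem}\label{th:rigid}
Each set ${\cal S}_\varepsilon$ is discrete.
\end{theorem}
\begin{proof}
The set ${\cal S}_\varepsilon$ is real analytic. If it is not discrete, the curve selection lemma provides a nonconstant real analytic arc $s\mapsto(b(s),\tau(s))$ in it. From now on all quantities are regarded as analytic functions of the real variable $s$, and we shorten the arc when necessary.

Along the arc $Q$ is real and $P$ is imaginary. So the exterior product of two derivatives of $Q$ is real, and the same holds for $P$. In particular, {\sc Claim P.2} gives the conservation law
\begin{equation}\label{cons}
\mu+\overline\mu=m,\qquad m \mbox{ a real constant}.
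\end{equation}
By (\ref{Q}) we have $Q\neq0$ and $Q\wedge(W+\overline W)=0$. Therefore
\begin{equation}\label{t}
\overline W=t\,Q-W
\end{equation}
for a real function $t$. The following two claims use only (\ref{cons}) and the fact that $Q$ is real.
\begin{enumerate}[{\sc {Claim} T}.1]
\item The function $\tau$ is not constant.
\item The eight functions $x,y,w,\mu,\overline x,\overline y,\overline w,t$ are algebraically independent over $\c$.
\end{enumerate}
By {\sc Claim T.2}, we may assume that $\mu$, $\Delta$, $A$ and $A+\overline A$ do not vanish. Write the velocity of the arc as $\lambda\sR+\nu\sS$. The vector $\dot Q=\lambda Q+\nu W$ is real, so (\ref{t}) yields
$$\overline\nu=-\nu,\qquad \overline\lambda=\lambda+t\nu .$$
Since $\dot\mu=\lambda A+\nu B$, the derivative of (\ref{cons}) is
$$\lambda\,(A+\overline A)+\nu\,(B-\overline B+t\overline A)=0 .$$
Hence $(\lambda,\nu)$ is a nonzero multiple of $(\overline B-B-t\overline A,\ A+\overline A)$.

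The left-hand side of the identity in {\sc Claim P.4} is real. Thus $C(\lambda,\nu)=\overline C(\lambda+t\nu,-\nu)$, where $\overline C$ is the form with conjugate coefficients. By homogeneity,
\begin{equation}\label{rel}
C\big(\overline B-B-t\overline A,\ A+\overline A\big)=\overline C\big(\overline B-B+tA,\ -A-\overline A\big).
\end{equation}
Once $\overline\mu$ is replaced by $m-\mu$, both sides are rational in the eight functions of {\sc Claim T.2}. So (\ref{rel}) is an identity in eight indeterminates. Comparing the coefficients of $t^3$, we find
$$\frac{C_0}{A^3}=-\frac{\overline{C_0}}{\overline A^{\,3}} .$$
The right-hand side does not involve $x$, $y$ or $w$. Therefore $C_0/A^3\in\c(\mu)$, which contradicts {\sc Claim P.4}.
\end{proof}

\begin{theorem}\label{th:finite}
There are only finitely many similarity classes of complete embedded minimal surfaces in $\r^3$ with genus one and one end.
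\end{theorem}
\begin{proof}
Suppose that $M_1,M_2,\dots$ are pairwise non-similar genus-one helicoids. By {\sc F.2}, we may assume that they converge smoothly, with multiplicity one, to a genus-one helicoid $M_\infty$. By {\sc F.1} and the compactness of the rotation group, we may also assume that each $M_n$ is a real multiple of a surface satisfying {\sc A.1}--{\sc A.3}. We will show that their parameters converge.

Write $M_\infty=\c/\Lambda-\{0\}$. The convergence gives embeddings $\psi_n$ into $M_n$ of compact sets that exhaust $M_\infty$, and the pulled-back metrics converge. Use $\psi_n$ to orient $M_n$ and to transport the cycles $\omega_1,\omega_2$. This determines $\tau_n$ and a coordinate $z_n$ on the torus $M_n\cup\{0\}$.

The two cycles are the cores of fixed annuli in $M_\infty$. So their extremal lengths on the $n$-th torus, which are $1/{\rm Im}\,\tau_n$ and $|\tau_n|^2/{\rm Im}\,\tau_n$, are bounded. Hence the forms $\psi_n^*dz_n$ are bounded in $L^2$. Any limit of them is a square integrable holomorphic form on $M_\infty$ with first period $1$, that is, it equals $dz$. Thus $\tau_n\to\tau$.

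Since $M_n$ has genus one, the image under $\psi_n$ of a small circle around the end bounds a disk containing the end of $M_n$. Consequently $z_n\circ\psi_n\to z$, and the conformal parametrizations converge locally uniformly on $\c-\Lambda$.

The height differentials of the $M_n$ are linear combinations of $dz$ and $\wp\,dz$, and so is their limit. By {\sc F.1} and (\ref{g0}), the axis of $M_\infty$ is the only direction whose height differential has no essential singularity at the end. So this axis is vertical, and $M_\infty$ is also a real multiple of a surface satisfying {\sc A.1}--{\sc A.3}.

The Gauss maps converge. Hence so do their zeros $a_n$, and the coefficients $-2b_n$ of the double poles of $dg_n/g_n$. It follows that the choice of $\varepsilon$ is eventually constant and that $(b_n,\tau_n)\to(b,\tau)$ in ${\cal S}_\varepsilon$. By Theorem \ref{th:rigid}, $(b_n,\tau_n)=(b,\tau)$ for large $n$. By Theorem \ref{th:data}, $M_n$ is then similar to $M_\infty$, a contradiction.
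\end{proof}

\begin{remark}
The compactness theorem {\sc F.2} is used only in Theorem \ref{th:finite}. Without it, Theorems \ref{th:data} and \ref{th:rigid} still show that the immersed genus-one helicoids form countably many similarity classes. They also show that the surfaces of \cite{whw} and \cite{hw1} are isolated among all genus-one helicoids, whether or not these contain lines.
\end{remark}
\begin{remark}
Theorem \ref{th:rigid} says that no infinitesimal deformation extends to an actual one. It does not say that the Jacobian of the period problem is nonzero at each solution.
\end{remark}

\section{Appendix: Technical computations}\label{sec:app}
In this section we write $g$ for $g_0$.

\medskip
\noindent{\sc Proof of claim P.1.} Put $L_j=b^j\partial_b^jL$, so that $\mu=L_1-L_2$ and $\sE L_j=jL_j+L_{j+1}$. From $\wp'''=12\wp\wp'$ we get
$$L_3=-y,\quad L_4=-w,\quad L_5=-12xy,\quad L_6=-12(y^2+xw),\quad L_7=-36yw-144x^2y .$$
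The formulas for $\sE$ follow at once. The heat equation for $\vartheta$ reads $4\pi\ri\,\partial_\tau L=L''+L'^2$. Differentiating it in $b$, we obtain
$$\sD L_1=L_3-2L_2^2,\qquad \sD L_2=L_4+2\mu L_3-2L_2^2,\qquad \sD L_3=L_5+2\mu L_4,$$
$$\sD L_4=L_6+2\mu L_5+6L_3^2,\qquad \sD L_5=L_7+2\mu L_6+20L_3L_4 .$$
These give $\sD\mu$, $\sD y$, $\sD w$ and $\sD(xy)$, and hence $\sD x$. Since $\sD b=-2L_2b$ and $\sD\tau=4\pi\ri\,b^2$, the formulas for $\sD W$ and $\sD Q$ follow from (\ref{Q}). Finally,
$$[\sE,\sD]=8\pi\ri\,b^2\partial_\tau-2(2L_2+L_3)\,\sE=2\sD+2y\,\sE .$$

\medskip
\noindent{\sc Proof of claim P.2.} The forms $\phi$ and $\phi_\pm=g^{\pm1}\phi$ are holomorphic on $M$, so they have no residue at the end. Let $X_0$ and $X_\pm$ be their primitives on $\c-\Lambda$, chosen to depend holomorphically on the parameters. Let a dot denote a holomorphic derivative in the parameters at fixed $z$, and set
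$$\Theta=\dot X_+\,\phi_-+\dot X_-\,\phi_+-2\dot X_0\,\phi .$$
Because $\phi_+\phi_-=\phi^2$, this form does not change if the derivatives are taken with some other local coordinate held fixed. For the same reason, the terms containing $\dot\omega_j$ cancel when we differentiate the relations $X_\pm(z+\omega_j)=X_\pm(z)+P_j$ and $X_0(z+\omega_j)=X_0(z)+Q_j$. We are left with
$$\Theta(z+\omega_j)-\Theta(z)=\dot P_j\,(\phi_++\phi_-)-2\dot Q_j\,\phi .$$
Integration over the boundary of a period parallelogram centered at $0$ gives
\begin{equation}\label{bil}
\oint\Theta=-2\,\big(P\wedge\dot P-Q\wedge\dot Q\big).
\end{equation}

To compute the residue, use the coordinate $v=\log g=2b/z+O(1)$ near the end. Put $\xi=\wp(z)-\wp(a)$. The addition formula for $\zeta$ gives
\begin{equation}\label{logg}
\partial_z\log g=-2b\,\xi-\frac{2\mu}{b}+\frac{\wp'(a)}{\xi},\qquad \partial_b\log g=-\frac{\wp'(z)}{\xi}.
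\end{equation}
Hence $X_0=v+{\rm const}+4\mu/v+O(v^{-2})$. For $|v|$ large, define
$$u_\pm(v)=\re^{\mp v}\int_{\mp\infty}^{v}\re^{\pm v'}X_0'(v')\,dv' .$$
These functions are single valued, because $\phi_\pm$ have no residue. They are bounded, as one sees by integrating along a horizontal half-line and a vertical segment of bounded length. So they are holomorphic at $v=\infty$. From $u_\pm'\pm u_\pm=X_0'=1+O(v^{-2})$ we get $u_\pm=\pm1+O(v^{-2})$.

Now $X_\pm=\re^{\pm v}u_\pm+{\rm const}$. Differentiating at fixed $v$, we see that $\Theta$ equals $(\dot u_++\dot u_--2\dot X_0)\,\phi$ plus constant multiples of $\phi_\pm$. The only term with a residue is $-8\dot\mu\,dv/v$. A positive circle in $z$ is a negative circle in $v$, so $\oint\Theta=16\pi\ri\,\dot\mu$. Together with (\ref{bil}), this proves the claim.

\medskip
\noindent{\sc Proof of claim P.3.} Write $\wp_0,\wp_1,\wp_2$ for $\wp(a),\wp'(a),\wp''(a)$, and set
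$$f=g\,\xi,\qquad u=\frac{\wp'(z)+\wp_1}{\xi},\qquad J=g\,(\wp_2+\wp_1u).$$
We have $\wp'(z)^2-\wp_1^2=4\xi^3+12\wp_0\xi^2+2\wp_2\xi$, and therefore $u_z=2\xi-(\wp_2+\wp_1u)/\xi$. Using (\ref{logg}) we find $f_b=-uf$ and
\begin{eqnarray*}
f_{bb}&=&4\xi f+12\wp_0f+J,\\
f_z&=&-f_b-2b\,\xi f-\tfrac{2\mu}{b}f,\\
J_z&=&2(\wp_1-b\wp_2)f+2b\,\wp_1f_b-\tfrac{2\mu}{b}J .
\end{eqnarray*}
Integrate these equations over a cycle, and let $I=\int f\,dz$. The last two equations eliminate $\int\xi f\,dz$ and $\int J\,dz$ from the first, which becomes
$$\mu\,b^2I''=(y-2\mu)\,bI'+(12x\mu-4\mu^2+y-w)\,I .$$
The corresponding component of $P$ is $-2bI$, and the claim follows.

\medskip
\noindent{\sc Proof of claim P.4.} The exterior derivative of {\sc Claim P.2} shows that
\begin{equation}\label{lag}
\mathsf{U}P\wedge\mathsf{V}P=\mathsf{U}Q\wedge\mathsf{V}Q
\end{equation}
for all holomorphic vector fields $\mathsf U$ and $\mathsf V$. Thus $\sD P\wedge\sE P=-8\pi\ri\,\Delta$. Also $P\wedge\sD P=8\pi\ri\,y$, by {\sc Claims P.1} and {\sc P.2}. In view of (\ref{wr}), this gives
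\begin{equation}\label{DP}
\mu\,\sD P=\Delta P-y\,\sE P,\qquad \mu\,\sR P=-yP+A\,\sE P .
\end{equation}
By (\ref{DP}) and {\sc Claims P.1} and {\sc P.3}, the $\cal R$-module spanned by $P$ and $\sE P$ is stable under $\sE$ and $\sD$. The same is true of the module spanned by $Q$ and $W$. Exterior products of two vectors from either module are given by elements of $\cal R$.

Along an arc we have $\dot P=\lambda\sR P+\nu\sS P$ and
$$\ddot P=\dot\lambda\,\sR P+\dot\nu\,\sS P+\lambda^2\sR^2P+\lambda\nu\,(\sR\sS+\sS\sR)P+\nu^2\sS^2P ,$$
and likewise for $Q$. By (\ref{lag}), the terms containing $\dot\lambda$ and $\dot\nu$ cancel in $\dot P\wedge\ddot P-\dot Q\wedge\ddot Q$. What remains is the cubic form $C$.

Since $\sR Q=Q$, its first coefficient is $C_0=\sR P\wedge\sR^2P$. Moreover, $P\wedge\sR^2P=\sR(P\wedge\sR P)=-8\pi\ri\,\sR A$. So (\ref{DP}) gives
\begin{equation}\label{C0}
C_0=8\pi\ri\,\frac{y}{\mu}\,\sR A+A\,C',\qquad C'\in{\cal R}.
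\end{equation}
The functions $A=\sR\mu$ and $\sR w=4w-6y^3/\Delta$ do not involve $x$, while $\sR y$ contains the term $-12xy^2/\Delta$. Therefore $\sR A$ is affine in $x$, with slope
$$-\frac{12y^2}{\Delta}\,\frac{\partial A}{\partial y}=-\frac{24\,y^3\,(w+\mu y)}{\Delta^3}.$$
Suppose that $C_0=\Psi(\mu)A^3$ with $\Psi$ rational. Choose $\mu>0$ that is not a pole of $\Psi$, and put $y=1$ and $w=-2\mu-1/\mu$. Then $\Delta=-1/\mu$, $A=0$ and $w+\mu y\neq0$. For a suitable $x$, formula (\ref{C0}) gives $C_0\neq0$, whereas $\Psi(\mu)A^3=0$. This contradiction proves the claim.

\medskip
\noindent{\sc Proof of claim T.1.} Assume that $\tau$ is constant, so that $b$ is not. By (\ref{Q}), $Q_1=-2bL''(b)$ and $Q_2=\tau Q_1-4\pi\ri\,b$. Since both are real, along the arc we have
$$\overline b=F(b),\qquad F(b):=-b-\frac{{\rm Im}\,\tau}{\pi}\,b\,L''(b).$$
Put $F^*(u)=\overline{F(\overline u)}$. Then $F^*(F(b))=b$ on the arc. By analytic continuation this holds on the whole complement in $\c$ of the poles of $F$, and so $F$ is injective there. But $F$ has double poles, a contradiction.

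\medskip
The last claim requires two lemmas. The first is a version of the Ax--Schanuel theorem of \cite{bcfn}. We include its short proof, which follows that paper.

\begin{lemma}\label{le:ax}
Let $Y$ be a smooth irreducible complex algebraic variety, and let $\Pi$ be a local fundamental matrix of an integrable system $d\Pi=\mathsf A\Pi$ with algebraic coefficients on $Y$. Let $H$ be the identity component of the Zariski closure of its monodromy group. If a nonconstant analytic arc is Zariski dense in $Y$, then the rational functions on $Y$ and the entries of $\Pi$, restricted to the arc, generate a field of transcendence degree at least $1+\dim[H,H]$ over $\c$.
\end{lemma}
\begin{proof}
Lift the arc to $Y\times{\rm GL}_N$ by means of $\Pi$, and let $V$ be the Zariski closure of the lift. It is irreducible, and its dimension is the transcendence degree in question. Let $U$ be the coordinate on ${\rm GL}_N$, and consider the algebraic form $\Omega=U^{-1}(dU-\mathsf AU)$. Locally $\Omega=K^{-1}dK$, where $K=\Pi^{-1}U$.

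Let $V^0$ be the Zariski open set of smooth points of $V$ at which $\Omega|_{TV}$ has its maximal rank $r$. We may assume that the lifted arc lies in $V^0$. The matrix $K$ is the identity on this arc, so $\dim V\geq r+1$.

By the constant rank theorem, the subspace $\Omega(T_pV)$ depends locally only on $K(p)$. So the algebraic map $p\mapsto\Omega(T_pV)$ is constant on the arc, and hence on $V^0$. Call its value $\mathfrak h$. The equation $d\Omega+\Omega\wedge\Omega=0$ shows that $\mathfrak h$ is a Lie algebra.

Continuation along a loop in $V^0$ multiplies $K$ by an element of the connected group with Lie algebra $\mathfrak h$. The monodromy of the projected loop therefore lies in this group. Since $V^0\to Y$ is dominant, the projected loops form a subgroup of finite index in $\pi_1(Y)$. Thus the Lie algebra of $H$ is contained in the algebraic hull of $\mathfrak h$. The derived algebra of this hull is $[\mathfrak h,\mathfrak h]$, by Chevalley's theorem \cite[Sect. 7.9]{borel}. Hence $r\geq\dim[H,H]$.
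\end{proof}

The second lemma is classical. Its reductive part follows from Goursat's lemma and \cite[Sect. 4.4]{del}. Its unipotent part is the Kummer theory of sections of abelian schemes \cite{andre}.

\begin{lemma}\label{le:mon}
Consider two non-isotrivial families of elliptic curves over $Y$, each with a section. Let $H$ be the identity component of the Zariski closure of the joint monodromy of their periods and of the elliptic logarithms of the sections.
\begin{enumerate}[a)]
\item If the families are not isogenous over any finite cover of $Y$, then $H=({\rm SL}_2\times{\rm SL}_2)\ltimes\c^{2n}$, where $n$ is the number of non-torsion sections.
\item Otherwise $H={\rm SL}_2\ltimes\c^{2n}$, where $n$ is the rank of the group generated by the two sections after they are identified through an isogeny.
\end{enumerate}
In both cases $\c^{2n}$ is a sum of standard representations, and so $H=[H,H]$.
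\end{lemma}

\noindent{\sc Proof of claim T.2.} Rescale the coordinate $z$ so that the branch values $e_j$ of $\wp$ satisfy $e_1-e_2=1$, and put $\ell=e_3-e_2$. We keep the names $\bo,\be,b,Z,\wp_0,\wp_1$ for the rescaled quantities. The functions $x,y,w,\mu,Q,W$ do not change, and we still have
$$Q=2b\,(\be+\wp_0\bo),\qquad W=\bo/b,\qquad \mu=bZ+b^2\wp_0,\qquad \be\wedge\bo=2\pi\ri .$$
The triple $(\ell,\wp_0,\wp_1)$ is a point of the Legendre family $\cal E$ of elliptic curves. The matrix
$$\Pi=\begin{pmatrix}\omega_1&\omega_2&b\\ \eta_1&\eta_2&Z\\ 0&0&1\end{pmatrix}$$
is a period matrix for the cohomology of the curve relative to $\{a,-a\}$. So it solves the Gauss--Manin system, which is algebraic on $\cal E$. Likewise, $\overline\Pi$ is a period matrix at the conjugate point of $\cal E$.

The point and its conjugate describe an arc in ${\cal E}\times{\cal E}$. Let $Y$ be a smooth Zariski open subset of the Zariski closure of this arc. Let $k$ be the algebraic closure of $\c(Y)$, and let $\cal K$ be the field obtained by adjoining to $k$ the restrictions to the arc of the entries of $\Pi$ and $\overline\Pi$. By {\sc Claim T.1}, neither family is isotrivial. Lemmas \ref{le:ax} and \ref{le:mon} then give
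\begin{equation}\label{as}
\td_\c{\cal K}\geq1+\dim H .
\end{equation}
The first section is torsion if and only if $b=q_1\omega_1+q_2\omega_2$ with rational constants $q_j$. By conjugation, this happens if and only if the second section is torsion. In that case $\wp_0$ and $Z-q_1\eta_1-q_2\eta_2$ are algebraic over $\c(\ell)$. We distinguish three cases.

\smallskip
{\em Case 1: the families are isogenous.} Here $\dim H=3+2n$ and $\td_\c k\leq1+n$. The isogeny gives
$$\overline{\bo}=c\,\bo\,\gamma,\qquad \overline{\be}=(c'\be+c''\bo)\,\gamma,$$
with $c,c',c''\in k$ and a constant matrix $\gamma\in{\rm GL}_2(\q)$. Conjugation reverses orientation, so $\det\gamma<0$. Legendre's relation gives $cc'=-1/\det\gamma>0$.

Since $Q=\overline Q$, we have
$$(\be+\wp_0\bo)\wedge\big((c'\be+c''\bo+c\,\overline{\wp_0}\,\bo)\,\gamma\big)=0 .$$
This is a homogeneous quadratic equation for $(\bo,\be)$ over $k$. It is nontrivial, because it contains the term $c'\be\wedge\be\gamma$ and $\gamma$ is not scalar. Being homogeneous, it is not a consequence of Legendre's relation. So the field $k_1=k(\bo,\be)$ has transcendence degree at most $2$ over $k$.

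The equation $Q=\overline Q$ also shows that $\overline b/b\in k_1$. Then (\ref{cons}) shows that $\overline Z\in k_1(b,Z)$, and so ${\cal K}=k_1(b,Z)$. If $d$ is the transcendence degree of $\cal K$ over $k_1$, then (\ref{as}) gives $3+n+d\geq4+2n$, that is,
$$d\geq n+1 .$$
This is impossible for $n=2$, because $d\leq2$. It is impossible for $n=0$, because then $b,Z\in k_1$.

If $n=1$, then $\overline b=c\,(rb+q_1\omega_1+q_2\omega_2)$ with rational constants $r,q_1,q_2$. If $\overline b/b\neq cr$, this equation shows that $b\in k_1$, and so $d\leq1$. If $\overline b=crb$, the transformation and multiplication formulas for $\zeta$ give $\overline Z-r\,(c'Z+c''b)\in k$. Then (\ref{cons}) takes the form
$$(1+cc'r^2)\,bZ\in k(b).$$
Since $cc'>0$, we get $Z\in k(b)$, and again $d\leq1$. So Case 1 does not occur.

\smallskip
{\em Case 2: the families are not isogenous and the sections are torsion.} Here $\dim H=6$. The relation $Q\wedge\bo=4\pi\ri\,b$ becomes
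$$(Q_1-4\pi\ri\,q_2)\,\omega_2=(Q_2+4\pi\ri\,q_1)\,\omega_1 .$$
The two coefficients are not both zero, since $Q$ is real and nonzero. Hence $\omega_2\in\c(Q_1,Q_2,\omega_1)$. It follows that $b$, $\be=Q/(2b)-\wp_0\bo$ and $Z$ are algebraic over $\c(Q_1,Q_2,\ell,\omega_1)$. The same argument applies to the conjugates, with the same $Q$. Thus $\cal K$ is algebraic over $\c(Q_1,Q_2,\ell,\omega_1,\overline\ell,\overline{\omega_1})$, which contradicts (\ref{as}).

\smallskip
{\em Case 3: the families are not isogenous and the sections are not torsion.} This is the only remaining case. Here $\dim H=10$, so $\td_\c{\cal K}\geq11$.

The invariants of the rescaled lattice satisfy
$$b^4g_2=12x^2-2w,\qquad b^6g_3=4x^3-b^4g_2\,x-y^2 .$$
So the numbers $b^2e_j$ are algebraic over $\c(x,y,w)$. Since $e_1-e_2=1$, the same holds for $b$, $\ell$, $\wp_0$ and $\wp_1$. Next, $Z$, $\bo$ and $\be$ are obtained rationally from these functions and $\mu$, $W$, $Q$. The same applies to the conjugates, and we have $\overline Q=Q$, $\overline\mu=m-\mu$ and $\overline W=tQ-W$.

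Finally, the relation $Q\wedge W=4\pi\ri$ expresses one component of $W$ in terms of $Q$ and the other component, say $W_j$. Therefore $\cal K$ is algebraic over the field generated by
$$x,\ y,\ w,\ \mu,\ \overline x,\ \overline y,\ \overline w,\ t,\ Q_1,\ Q_2,\ W_j .$$
These eleven functions must be algebraically independent, and this proves the claim. \hfill$\Box$

\end{document}
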